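\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[letterpaper,top=2cm,bottom=2cm,left=3cm,right=3cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\lra}{\longrightarrow}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\kk}{\mathbf k}
\newcommand{\one}{\mathbf 1}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\bc}{\mathbf c}
\newcommand{\be}{\mathbf e}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\fU}{\mathfrak U}
\newcommand{\sC}{\mathsf C}
\newcommand{\sE}{\mathsf E}
\newcommand{\sF}{\mathsf F}
\newcommand{\sK}{\mathsf K}
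\newcommand{\sM}{\mathsf M}
\newcommand{\Kb}{\mathrm K^b}
\newcommand{\Coh}{\mathsf{Coh}}
\newcommand{\RG}{\mathrm R\Gamma}
\newcommand{\hot}{\mathbin{\widehat\otimes}}
\newcommand{\sh}[1]{\langle #1\rangle}
\newcommand{\bmat}[3]{\genfrac{[}{]}{0pt}{}{#1;\,#2}{#3}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\HOM}{HOM}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\wt}{wt}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\title{Coherent sheaves, KLR algebras and a categorification of the Lusztig integral form of a quantum Kac--Moody algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
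\maketitle

\begin{abstract}
For every symmetrizable Kac--Moody algebra, we realize the entire Lusztig integral form of its quantum group, Cartan subalgebra included, as the Grothendieck ring of an idempotent complete monoidal triangulated category. This category glues KLR algebras to equivariant vector bundles on products of projective spaces, and it acts on the homotopy categories of 2-representations.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper categorifies the Lusztig integral form of an arbitrary symmetrizable quantum Kac--Moody algebra, without adjoining weight idempotents. The two halves of the algebra come from Khovanov--Lauda--Rouquier (KLR) algebras, and the Cartan part comes from equivariant sheaves on projective spaces. The commutator relation becomes an exact triangle whose third term is a line bundle on $\PP^1$.

\vspace{0.07in}

Fix a symmetrizable Cartan matrix $(a_{ij})_{i,j\in I}$ with symmetrizers $d_i$, and an algebraically closed field $\kk$ in which the $d_i$ are nonzero. Let $\cA=\Z[q,q^{-1}]$. The integral form $U_\cA$ is the $\cA$-subalgebra of the quantum group generated by the divided powers $e_i^{(n)},f_i^{(n)}$ and the elements $K_\mu$; see Section~\ref{sec_prelim}. For a sum of simple roots $\gamma=\sum\gamma^i\alpha_i$ put
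\[
\PP^\gamma=\prod_{i\in I}S^{\gamma^i}(\PP^1)\cong\prod_{i\in I}\PP^{\gamma^i},\qquad \PP=\bigsqcup_\gamma\PP^\gamma .
\]
Let $\Gm$ act so that the coordinate on the line of colour $i$ has weight $2d_i$. As in~\cite{Kh1}, pushforward along addition of divisors defines a monoidal structure $\star$ on $\Coh^{\Gm}(\PP)=\bigoplus_\gamma\Coh^{\Gm}(\PP^\gamma)$. Let $\dot\fU$ be the idempotent completed KLR 2-category~\cite{KL3,Ro}.

\begin{thm}\label{thm_main}
There are a $\kk$-linear idempotent complete monoidal triangulated category $\cU$, with a grading shift $\sh1$, and an isomorphism of $\cA$-algebras
\[
K_0(\cU)\ \cong\ U_\cA ,
\]
with the following properties.
\begin{enumerate}
\item[(a)] As a thick monoidal category with a grading shift, $\cU$ is generated by objects $\sE_i,\sF_i$ and invertible objects $\sK_\mu$, with classes $e_i,f_i,K_\mu$. The graded Hom spaces between products of the $\sE_i$ form the KLR algebras. Those between products of the $\sF_i$ form the opposite algebras.
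\item[(b)] There is an exact monoidal functor $\Psi:D^b\Coh^{\Gm}(\PP)\to\cU$. For each $\gamma$ it is fully faithful on equivariant vector bundles on $\PP^\gamma$. It takes $\cO(c-n)$ on $\PP^{n\alpha_i}$ to an object of class $\bmat{K_i}{c}{n}$.
\item[(c)] There are isomorphisms $\sE_j\sF_i\cong\sF_i\sE_j$ for $i\ne j$, and exact triangles
\begin{equation}\label{eq_triangle}
\Psi\bigl(\cO_{\PP^{\alpha_i}}(-1)\bigr)\lra\sE_i\sF_i\lra\sF_i\sE_i\lra\Psi\bigl(\cO_{\PP^{\alpha_i}}(-1)\bigr)[1].
\end{equation}
\item[(d)] There is a conservative exact monoidal functor $\cU\to\prod_\lambda\Kb(\dot\fU1_\lambda)$, the product over all weights, which lifts $a\mapsto(a1_\lambda)_\lambda$. Its component at $\lambda$ takes $\sE_i,\sF_i$ to the generating 1-morphisms, $\sK_\mu$ to $1_\lambda\sh{(\mu,\lambda)}$, and $\Psi(\cG)$ to $\RG(\cG(\lambda))\otimes1_\lambda$.
\end{enumerate}
\end{thm}

By (d), $\cU$ acts on the bounded homotopy category of any graded idempotent complete 2-representation, for instance on perfect complexes over cyclotomic KLR algebras~\cite{KK}. Idempotent completeness is an essential part of the statement. Without it, one could cut a Grothendieck ring down to any subring by passing to a dense subcategory~\cite{Th}.

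The construction starts from one observation. In weight $\lambda$, the generating function of clockwise bubbles of colour $i$ is a Laurent series $u^{-\lambda_i}+\cdots$, and so it is the transition function of a line bundle of degree $\lambda_i$ on $\PP^1$. The cohomology of this bundle, twisted by $\cO(-1)$, is the fibre of the crossing $E_iF_i\to F_iE_i$, whatever the sign of $\lambda_i$. We isolate a class of diagrams in which the bubble series can be treated as an indeterminate Laurent series with no leading term. The main technical result, Theorem~\ref{thm_basis}, is a basis theorem for these diagrams.

From them we first build a monoidal triangulated category $\cE$, generated by the $\sE_i$ and their duals on one side. It has a categorical triangular decomposition. Write $R_\alpha$ for the KLR algebra of weight $\alpha$, and $S_\gamma$ for the ring of functions on $\prod_iS^{\gamma^i}(\mathbb A^1)$.

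\begin{thm}\label{thm_PBW}
The category $\cE$ has finite-dimensional Hom spaces. It has an exhaustive filtration by thick subcategories, indexed by a well-ordering of the triples $t=(\alpha,\gamma,\beta)$ of sums of simple roots, with Verdier quotients
\[
\cE_{\preceq t}/\cE_{\prec t}\ \simeq\ \Kb\bigl((R_\alpha\otimes S_\gamma\otimes R_\beta^{\rm op})\text{-proj}\bigr).
\]
Here proj denotes finitely generated graded projective modules.
\end{thm}

The category $\cU$ is obtained from $\cE$ by adjoining the $\sK_\mu$. Section~\ref{sec_diagrams} treats the diagrams, Section~\ref{sec_sheaves} the sheaves, and Section~\ref{sec_K0} contains the proofs of both theorems. A straightening argument is postponed to Section~\ref{sec_span}.

\vspace{0.07in}

The categorifications in~\cite{La,KL3,Ro} concern the idempotented form, in which the Cartan subalgebra is replaced by weight projectors. The problem of categorifying $U_\cA(\mathfrak{sl}_2)$ itself was raised by Mart\'inez and by Guti\'errez--Mart\'inez--Szwej--Wildon; see~\cite{GMSW} and the introduction to~\cite{Kh1}. Khovanov used sheaves on projective spaces to categorify a graded cover of its Cartan subalgebra~\cite{Kh1}, and then that subalgebra~\cite{Kh2}. Khovanov--Martinez--Zhou~\cite{KMZ} ask for categorifications of enveloping algebras without idempotents, and expect them to be related to the idempotented ones. Theorem~\ref{thm_main} provides such a categorification of $U_\cA$ in all symmetrizable types.

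Several ideas are borrowed. The convolution of sheaves and the monoidal functors $\RG(\cG(\lambda))$ are from~\cite{Kh1}. We invert a skyscraper sheaf by a colimit, as in~\cite{Kh2}; compare also~\cite{KKOP}. Cones between infinite sums of identity functors appear in the 2-Verma modules of Naisse--Vaz~\cite{NV}, which build on~\cite{KK}. KLR categories with one-sided duals are studied in~\cite{Qu}, and we handle bubbles by generating functions as in~\cite{BSW}. The proof relies on Webster's nondegeneracy theorem~\cite{We}, which is the reason for the condition on the characteristic. We do not treat the comultiplication, and we do not claim that $\cU$ is rigid or has finite-dimensional Hom spaces.

\section{The integral form and the KLR 2-category}\label{sec_prelim}

{\bf The integral form.}
The set $I$ is finite, and $d_ia_{ij}=d_ja_{ji}$. Choose a weight lattice $\Lambda$ with linearly independent roots $\alpha_i\in\Lambda$ and linearly independent coroots $h_i\in\Lambda^*$. Write $(\,,\,)$ for the pairing of $\Lambda^*$ with $\Lambda$, and $\lambda_i=(h_i,\lambda)$. Let $Q_+\subset Q$ be the monoid and the group generated by the $\alpha_i$, and put $|\gamma|=\sum\gamma^i$. We also embed $Q$ in $\Lambda^*$ by $\alpha_i\mapsto d_ih_i$, and fix any lattice $Q\subset\Xi\subset\Lambda^*$.

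The quantum group $U$ over $\Q(q)$ has generators $e_i,f_i$ and a group of elements $K_\mu$, $\mu\in\Xi$. They satisfy the quantum Serre relations and
\[
K_\mu e_i=q^{(\mu,\alpha_i)}e_iK_\mu,\qquad K_\mu f_i=q^{-(\mu,\alpha_i)}f_iK_\mu,\qquad
e_if_j-f_je_i=\delta_{ij}\frac{K_i-K_i^{-1}}{q_i-q_i^{-1}},
\]
where $q_i=q^{d_i}$ and $K_i=K_{\alpha_i}$. The subalgebra $U_\cA$ contains the elements
\[
\bmat{K_i}{c}{n}=\prod_{s=1}^n\frac{q_i^{c-s+1}K_i-q_i^{-c+s-1}K_i^{-1}}{q_i^s-q_i^{-s}} .
\]
There is a triangular decomposition $U\cong U^+\otimes\Q(q)[\Xi]\otimes U^-$. It implies that the homomorphism $U\to\prod_\lambda\dot U1_\lambda$, $a\mapsto(a1_\lambda)$, is injective, where $\dot U$ is the idempotented form. See~\cite{Lu}.

\vspace{0.07in}

{\bf KLR algebras.}
Fix a homogeneous choice of KLR parameters. The KLR category is generated by objects $E_i$, dots $x:E_i\to E_i$ of degree $2d_i$, and crossings $\tau:E_iE_j\to E_jE_i$ of degree $-(\alpha_i,\alpha_j)$. We use the relations of~\cite{Br}. In particular $x_1\tau-\tau x_2=\delta_{ij}$, with strands numbered from the left. Put $E_\ba=E_{a_1}\cdots E_{a_n}$. Let $R(\ba,\bb)$ be the graded space of morphisms $E_\ba\to E_\bb$, and let $R_\alpha$ be the sum of these over all $\ba,\bb$ of weight $\alpha$.

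We need the following facts~\cite{KL1,KL2,Ro}. Polynomials in the dots that are symmetric in each colour are central. The indecomposable graded projective $R_\alpha$-modules, up to shift, give a basis of the weight $\alpha$ part of $U^+_\cA$. Finally, the basis theorem gives:
\begin{enumerate}
\item[(M)] $R(i\ba,j\bb)$ is spanned by elements $(E_j\otimes r)(\tau\otimes1)(E_i\otimes r')$ and, if $i=j$, elements $x^n\otimes r$. The mirror statement holds for $R(\ba i,\bb j)$.
\end{enumerate}

{\bf The 2-category.}
Let $\fU$ be the KLR 2-category, in the conventions of~\cite{Br,CL}. Its objects are the weights. A \emph{word} $Y$ is a product of letters $E_i,F_i$, of weights $\pm\alpha_i$. Write $\fU(Y,Y')_\lambda$ for the graded space of 2-morphisms $Y1_\lambda\to Y'1_\lambda$, and $\one$ for the empty word. Put $F_\bb=F_{b_n}\cdots F_{b_1}$. The words $E_\ba F_\bb$ are called \emph{normal}. Besides $x$ and $\tau$ we use
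\[
\eta:\one\to F_iE_i,\qquad\varepsilon:E_iF_i\to\one,\qquad\eta':\one\to E_iF_i .
\]
The first two form an adjunction. Under it, $s\in R(\ba,\bb)$ has a mate $s^\vee:F_\bb\to F_\ba$, and $\tau$ gives the crossing
\[
\sigma=(F_iE_j\otimes\varepsilon)(F_i\otimes\tau\otimes F_i)(\eta\otimes E_jF_i):E_jF_i\lra F_iE_j .
\]
Next to a cup or a cap, $x$ means the dot on its strand $E_i$.

The shift $\sh m$ raises degrees by $m$ and corresponds to $q^m$. \emph{Our $F_i1_\lambda$ is that of~\cite{KL3} shifted by $\sh{d_i(1-\lambda_i)}$.} Then $\eta$ and $\varepsilon$ have degree $0$, $\sigma$ has degree $-(\alpha_i,\alpha_j)$, and $\eta'1_\lambda$ has degree $2d_i(1-\lambda_i)$. The class of $F_i1_\lambda$ is $q_i^{-1}K_i^{-1}f_i1_\lambda$.

Let $\Pi_\lambda=\fU(\one,\one)_\lambda$. It contains the clockwise bubbles $o_{i,n}$, $n\in\Z$, of degree $2d_i(n+1-\lambda_i)$. For $n\ge0$ we have $o_{i,n}=\varepsilon x^n\eta'$, and for $n<0$ these are the fake bubbles. Their generating function has the form
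\[
O_i(u)=\sum_no_{i,n}u^{-n-1}\ \in\ u^{-\lambda_i}\bigl(1+u^{-1}\Pi_\lambda[[u^{-1}]]\bigr).
\]
Rational functions are expanded in powers of $u^{-1}$. We write $\res$ for the coefficient of $u^{-1}$ and $[\ ]_+$ for the polynomial part. The following relations hold~\cite{KL3,CL,Br,BE}. None of the scalars in them depends on $\lambda$.
\begin{enumerate}
\item[(U1)] If $i\ne j$, then $\sigma$ is invertible. If $i=j$, the following map is invertible:
\begin{align*}
(\sigma,\varepsilon,\varepsilon x,\dots,\varepsilon x^{\lambda_i-1})&:E_iF_i1_\lambda\to F_iE_i1_\lambda\oplus1_\lambda^{\oplus\lambda_i}&&(\lambda_i\ge0),\\
(\sigma,\eta,x\eta,\dots,x^{-\lambda_i-1}\eta)&:E_iF_i1_\lambda\oplus1_\lambda^{\oplus-\lambda_i}\to F_iE_i1_\lambda&&(\lambda_i\le0).
\end{align*}
\item[(U2)] Dots and crossings slide around nested cups $\eta'$, up to nonzero scalars.
\item[(U3)] (Curls.) For $p\in\kk[u]$ one has $\sigma\,p(x)\eta'=-[pO_i]_+(x)\,\eta$, with the bubbles outside the cup.
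\item[(U4)] (Bubble slides.) $O_i(u)\otimes E_j=\rho_{ij}(u,x)\,(E_j\otimes O_i(u))$ and $F_j\otimes O_i(u)=\rho_{ij}(u,x^\vee)\,(O_i(u)\otimes F_j)$, for a homogeneous series $\rho_{ij}\in u^{-a_{ij}}(1+u^{-1}\kk[x][[u^{-1}]])$. Here $\rho_{ii}=(u-x)^{-2}$, and for $i\ne j$ the series is the KLR polynomial, rescaled to be monic in $u$.
\end{enumerate}

\begin{lem}\label{lem_move}
Put $\Theta(p)=(E_i\otimes\sigma)(\tau\otimes F_i)(E_j\otimes p(x)\eta')$ for $p\in\kk[u]$. There are nonzero scalars $\theta_{ij}$, with $\theta_{ii}=-1$, such that, as 2-morphisms $E_j\to E_iF_iE_j$,
\begin{equation}\label{eq_move}
p(x)\eta'\otimes E_j=\theta_{ij}\Theta(p)+\delta_{ij}\res\frac{p(u)}{(u-x_1)(u-x_3)}\bigl(E_i\otimes\eta\otimes O_i(u)\bigr).
\end{equation}
\end{lem}

\begin{proof}
A defining relation of~\cite{KL3,CL} expands the identity of $F_iE_j$ as a multiple of the double crossing plus, when $i=j$, terms with bubbles. Applied to the last two strands of $\eta'\otimes E_j$, it gives the case $p=1$. Multiply this case by $p(x_1)$. If $i\ne j$, then $p(x_1)\Theta(1)=\Theta(p)$. If $i=j$, then $p(x_1)\tau=\tau p(x_2)+\frac{p(x_1)-p(x_2)}{x_1-x_2}$, and (U3) gives
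\[
p(x_1)\Theta(1)=\Theta(p)-\res\frac{p(u)-p(x_1)}{(u-x_1)(u-x_3)}\bigl(E_i\otimes\eta\otimes O_i(u)\bigr).
\]
Substitution gives \eqref{eq_move}.
\end{proof}

Call a graded vector space \emph{bounded} if it is finite-dimensional in each degree and zero in all sufficiently negative degrees.

\begin{thm}[Webster {\cite[Theorem A]{We}}]\label{thm_nondeg}
The ring $\Pi_\lambda$ is polynomial on the $o_{i,n}$ with $n\ge\lambda_i$. The $\Pi_\lambda$-module $\fU(Y,Y')_\lambda$ is free. A basis is obtained by choosing a reduced diagram for each matching of the endpoints, and placing any number of dots at a chosen point of each strand. Moreover, $K_0(\dot\fU)\cong\dot U_\cA$.
\end{thm}

In particular, $\fU(Y,Y')_\lambda$ is bounded.

\section{Diagrams that are uniform in the weight}\label{sec_diagrams}

\subsection{Categories \texorpdfstring{$\cD$ and $\cV$}{D and V}}

The ring $S_\gamma$ consists of polynomials in variables $u_{i,1},\dots,u_{i,\gamma^i}$ of degree $2d_i$ that are symmetric in each colour. Write $s\mapsto\sum s'\otimes s''$ for the inclusion $S_{\gamma+\delta}\subset S_\gamma\otimes S_\delta$. For $g=(g_i)\in\kk[u]^I$ put $g^{\otimes\gamma}=\prod_{i,k}g_i(u_{i,k})$. These elements span $S_\gamma$, and the inclusion takes $g^{\otimes(\gamma+\delta)}$ to $g^{\otimes\gamma}\otimes g^{\otimes\delta}$.

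A \emph{family} $\phi:Y\to Y'$ of \emph{level} $\gamma\in Q_+$ and \emph{degree} $m$ is a collection of linear maps
\[
\phi_\lambda:S_\gamma\lra\fU(Y,Y')_\lambda,\qquad\lambda\in\Lambda,
\]
with $\phi_\lambda$ homogeneous of degree $m-2(\gamma,\lambda)$. Families are composed and tensored by
\[
(\phi\psi)_\lambda(s)=\sum\phi_\lambda(s')\psi_\lambda(s''),\qquad
(\phi\otimes\psi)_\lambda(s)=\sum\phi_{\lambda+\nu}(s')\otimes\psi_\lambda(s''),
\]
where $\nu$ is the weight of the source of $\psi$. Levels add. Degrees add too, except that the degree of $\phi\otimes\psi$ has the extra term $-2(\gamma,\nu)$, with $\gamma$ the level of $\phi$. The \emph{evaluations} $\ev_\lambda\phi=\phi_\lambda(1)$ respect both operations.

The families of a given level and degree form a product of finite-dimensional spaces. We give this space the product topology. It is then linearly compact, so continuous linear maps between closed subspaces of such spaces have closed images. Both operations above are continuous.

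The 2-morphisms $x,\tau,\eta,\varepsilon$ are families of level $0$. Define families $\zeta_i:\one\to E_iF_i$ and $b_{i,n}:\one\to\one$, $n\in\Z$, of level $\alpha_i$ by
\[
(\zeta_i)_\lambda(p)=p(x)\eta',\qquad(b_{i,n})_\lambda(p)=\res u^np(u)O_i(u),\qquad p\in S_{\alpha_i}=\kk[u].
\]
Their degrees are $2d_i$ and $2d_i(n+1)$. Note that $b_{i,n}\to0$ as $n\to-\infty$. Put $B_i(u)=\sum_nb_{i,n}u^{-n-1}$.

A \emph{layer} is one of $x,\tau,\eta,\varepsilon,\zeta_i,b_{i,n}$, tensored with identities on both sides. Let $\cD(Y,Y')_{\gamma,m}$ be the closed span of the composites of layers that have level $\gamma$ and degree $m$. This defines a monoidal category $\cD$. The cap $F_iE_i\to\one$ is deliberately not a generator.

To compute the value of a diagram on $g^{\otimes\gamma}$, replace each $\zeta_i$ by $g_i(x)\eta'$ and each $B_i$ by $g_iO_i$. Therefore:
\begin{equation}\label{eq_transfer}
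\text{(U2), (U3), (U4) and \eqref{eq_move} hold in $\cD$, with $\zeta_i,B_i$ in place of $\eta',O_i$.}
\end{equation}
For (U3) and \eqref{eq_move}, replace $p$ by $pg_i$. For (U4), multiply by $g_i(u)$. For (U2), use that the product of the $g_i(x)$ over the nested cups is central in the KLR algebra.

The ring $S_\gamma$ acts on families of level $\gamma$ by $(s\cdot\phi)_\lambda(r)=\phi_\lambda(sr)$. One has
\begin{equation}\label{eq_Leibniz}
s\cdot(\phi\psi)=\sum(s'\cdot\phi)(s''\cdot\psi),
\end{equation}
and likewise for $\otimes$. Since $u\cdot\zeta_i=x\zeta_i$ and $u\cdot b_{i,n}=b_{i,n+1}$, this action preserves $\cD$.

\vspace{0.07in}

For a graded space $N$ and a bounded space $W$, let $N\hot W$ have degree $m$ part $\prod_rN_{m-r}\otimes W_r$. The objects of the additive category $\cV$ are finite direct sums of pairs $(Y,W)$, where $Y$ is a word and $W$ is a bounded graded module over some $S_\gamma$. We call $\gamma$ the level of the pair. A morphism $(Y,W)\to(Y',W')$ is an $S_\gamma$-linear map of degree zero
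\[
W\lra\cD(Y,Y')_{\gamma-\gamma'}\hot W' ,
\]
where $S_\gamma$ acts on the target through $S_{\gamma-\gamma'}\otimes S_{\gamma'}$. There are no nonzero morphisms unless $\gamma-\gamma'\in Q_+$.

Morphisms are matrices with entries in $\cD$, and they are composed as matrices. The resulting sums converge. Indeed, the degrees of the entries of a column tend to $-\infty$, so almost all of them vanish at any given $\lambda$ and $s$. The composite is $S_\gamma$-linear by \eqref{eq_Leibniz}. The formula
\[
(Y,W)\otimes(Y',W')=\bigl(YY',\,(W\otimes W')\sh{-2(\gamma,\wt Y')}\bigr),
\]
with the right side of level $\gamma+\gamma'$, makes $\cV$ monoidal. We usually omit $\otimes$ between objects. We write $Y$ for $(Y,\kk)$ of level $0$, and $W$ for $(\one,W)$.

Evaluation takes $X=(Y,W)$ to the possibly infinite direct sum
\[
X_\lambda=Y1_\lambda\otimes W\sh{-2(\gamma,\lambda)},
\]
and it takes morphisms to column-finite matrices of degree zero. It is monoidal, in the sense that $(XX')_\lambda=X_{\lambda+\wt X'}X'_\lambda$.

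Let $V_{i,c}=\kk((u^{-1}))/u^c\kk[[u^{-1}]]$, with $\deg u=2d_i$, viewed as an object of level $0$. It has a basis $u^m$, $m>c$. Define a complex in cohomological degrees $0$ and $1$:
\begin{equation}\label{eq_H}
H_i(c)=\bigl(S_{\alpha_i}\xrightarrow{\ B_i\ }V_{i,c}\bigr),\qquad p\longmapsto pB_i=\sum_mb_{i,-m-1}\otimes u^mp .
\end{equation}
The differential is $S_{\alpha_i}$-linear because $u\cdot b_{i,n}=b_{i,n+1}$. Identify $V_{i,-1}$ with $\kk[u]$. For $i\ne j$ let $J_{ij}$ be the complex $\sigma:E_jF_i\sh{-(\alpha_i,\alpha_j)}\to F_iE_j$. Let $J_{ii}$ be
\[
S_{\alpha_i}\xrightarrow{\ p\,\mapsto\,(p(x)\zeta_i,\ [pB_i]_+)\ }E_iF_i\sh{-2d_i}\oplus V_{i,-1}\xrightarrow{\ (\sigma,\ p\,\mapsto\,p(x)\eta)\ }F_iE_i .
\]
This is a complex by the curl relation.

\begin{lem}\label{lem_J}
The complex $(J_{ij})_\lambda$ is contractible for all $i,j,\lambda$.
\end{lem}

\begin{proof}
For $i\ne j$ this is (U1). Let $i=j$. The component of $p\mapsto[pO_i]_+$ from $u^{\max(\lambda_i,0)}\kk[u]$ to $u^{\max(-\lambda_i,0)}\kk[u]$ is unitriangular, hence invertible. Cancel it. If $\lambda_i\le0$, the isomorphism of (U1) remains. If $\lambda_i\ge0$, then $[u^nO_i]_+=0$ for $n<\lambda_i$, and there remains
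\[
1_\lambda^{\oplus\lambda_i}\xrightarrow{(x^n\eta')}E_iF_i1_\lambda\xrightarrow{\ \sigma\ }F_iE_i1_\lambda .
\]
This is split exact by (U1), because the matrix $(\varepsilon x^{m+n}\eta')_{0\le m,n<\lambda_i}$ has entries $1$ for $m+n=\lambda_i-1$ and $0$ for $m+n<\lambda_i-1$.
\end{proof}

\subsection{A basis theorem}

Let $Z$ be the commutative ring, graded by level and degree, whose homogeneous elements are arbitrary infinite linear combinations of monomials in the symbols $b_{i,n}$ of a fixed level and degree. For each $N$, only finitely many of these monomials have all indices $n\ge-N$. Hence the combinations converge in $\cD$, and we get a continuous homomorphism $Z\to\cD(\one,\one)$. The evaluations $Z\to\Pi_\lambda$, $b_{i,n}\mapsto o_{i,n}$, have two properties.
\begin{enumerate}
\item[(Z1)] A homogeneous element killed by every $\ev_\lambda$ is zero.
\item[(Z2)] $\ev_\lambda Z_{\gamma,m}=0$ if $m<2(\gamma,\lambda)$.
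\end{enumerate}
Indeed, $\ev_\lambda$ kills the monomials containing some $b_{i,n}$ with $n<\lambda_i-1$, and it sends the other monomials of a given level to distinct monomials of $\Pi_\lambda$. Taking all $\lambda_i\ll0$ gives (Z1). Property (Z2) holds because $\Pi_\lambda$ has no elements of negative degree.

By a \emph{free} $Z$-module we mean $A=Z\hot\bar A$, where $\bar A$ is bigraded, bounded, and has finitely many levels. Put $A_\lambda=\Pi_\lambda\otimes\bar A$; by (Z2), evaluation gives a map $A\to A_\lambda$. Homomorphisms of free modules are required to be continuous and to preserve level and degree. They are given by matrices over $Z$.

Put $\sM(Y)=\cD(\one,Y)$ and $\sM(Y,W)=\sM(Y)\hot W$, with $W$ placed in its level. The ring $Z$ acts by precomposition. A morphism $X\to X'$ of $\cV$ induces a continuous $Z$-linear map $\sM(X)\to\sM(X')$, compatible with evaluation, and
\begin{equation}\label{eq_rep}
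\Hom_\cV(S_\gamma\sh m,X)=\sM(X)_{\gamma,m}.
\end{equation}
Let $\zeta_\bb:\one\to E_\bb F_\bb$ and $\varepsilon_\bb:E_\bb F_\bb\to\one$ denote nested cups and nested caps.

\begin{prop}\label{prop_span}
\begin{enumerate}
\item[(a)] The level zero part of $\cD(E_{\ba'}F_{\bb'},E_\ba F_\bb)$ is spanned by the elements $(E_\ba\otimes\varepsilon_\be\otimes F_\bb)(r\otimes s^\vee)$, with $r\in R(\ba',\ba\be)$ and $s\in R(\bb\be,\bb')$.
\item[(b)] The map $Z\hot R(\bb,\ba)\to\sM(E_\ba F_\bb)$, $z\otimes r\mapsto(r\otimes F_\bb)\zeta_\bb z$, is onto.
\item[(c)] For any words $Y_1,Y_2$, the last differential of $\sM(Y_1J_{ij}Y_2)$ is onto.
\end{enumerate}
\end{prop}

This is proved in Section~\ref{sec_span}. The next lemma passes from statements in each weight to statements over $Z$. Its point is that setting all $b_{i,n}$ to zero is the limit of $\ev_\lambda$ for very dominant $\lambda$.

\begin{lem}\label{lem_split}
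Let $\phi:A\to A'$ be a homomorphism of free $Z$-modules such that every $A_\lambda\to A'_\lambda$ is injective. Then $\phi$ is split injective with a free cokernel. Consequently, a finite complex of free modules is exact if all of its evaluations are exact.
\end{lem}

\begin{proof}
Let $\bar\phi:\bar A\to\bar A'$ be the matrix formed by the entries of $\phi$ of level zero. Suppose that $a\in\bar A$ is homogeneous and $\bar\phi(a)=0$. The coefficients of $\phi(a)$ in a homogeneous basis of $\bar A'$ then have nonzero levels. Their degrees are bounded above, because $\bar A'$ is bounded. By (Z2), they are all killed by $\ev_\lambda$ once every $\lambda_i$ is large. Hence $a=0$, and $\bar\phi$ is injective.

Choose a bigraded complement $\bar A''$ to its image, and identify $\bar A\oplus\bar A''$ with $\bar A'$. The map $A\oplus(Z\hot\bar A'')\to A'$ has the form $1+\psi$, where all entries of $\psi$ have nonzero level. Since $\bar A'$ has finitely many levels, $\psi$ is nilpotent. So this map is invertible. The last claim follows by splitting off the leftmost term repeatedly.
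\end{proof}

\begin{thm}\label{thm_basis}
For every word $Y$, the $Z$-module $\sM(Y)$ is free, and evaluation gives isomorphisms $\sM(Y)_\lambda\cong\fU(\one,Y)_\lambda$ for all $\lambda$.
\end{thm}

\begin{proof}
It is enough to find a continuous surjection $A\to\sM(Y)$ from a free module that induces isomorphisms $A_\lambda\cong\fU(\one,Y)_\lambda$. Such a map is injective by (Z1), and its inverse is continuous by linear compactness.

For normal $Y$, take the map of Proposition~\ref{prop_span}(b), with the gradings shifted by those of $\zeta_\bb$. Its evaluations are isomorphisms by Theorem~\ref{thm_nondeg}.

Otherwise $Y=Y_1F_iE_jY_2$. Induct on the length of $Y$, and then on the number of pairs of letters with an $F$ to the left of an $E$. The complex $\sM(Y_1J_{ij}Y_2)$ has the form $A'\to A''\to\sM(Y)$, with $A'=0$ if $i\ne j$. By induction $A'$ and $A''$ are free and have the expected evaluations. By Lemma~\ref{lem_J}, the sequences
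\[
0\lra A'_\lambda\lra A''_\lambda\lra\fU(\one,Y)_\lambda\lra0
\]
are exact. Lemma~\ref{lem_split} shows that $A=A''/A'$ is free, with $A_\lambda\cong\fU(\one,Y)_\lambda$. It maps onto $\sM(Y)$ by Proposition~\ref{prop_span}(c).
\end{proof}

\subsection{The triangulated category \texorpdfstring{$\cT$}{T}}

Let $\cN\subset\Kb(\cV)$ consist of the complexes $N$ such that $N_\lambda$ is contractible for every $\lambda$. It is a thick two-sided tensor ideal. Let $\cT$ be the idempotent completion~\cite{BS} of $\Kb(\cV)/\cN$. This is a monoidal triangulated category, and evaluation descends to it. Evaluation is conservative on $\Kb(\cV)/\cN$ by definition. It is conservative on $\cT$ as well, since $X\oplus X[1]$ lies in the uncompleted quotient for every $X\in\cT$.

Lemma~\ref{lem_J} gives isomorphisms and exact triangles in $\cT$:
\begin{equation}\label{eq_comm}
E_jF_i\sh{-(\alpha_i,\alpha_j)}\cong F_iE_j\quad(i\ne j),\qquad
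H_i(-1)\to E_iF_i\sh{-2d_i}\xrightarrow{\sigma}F_iE_i\to H_i(-1)[1].
\end{equation}
Let $\cP\subset\cV$ be the full subcategory of finite sums of pairs $(Y,W)$ with $Y$ normal and $W$ a free module. Thus $W=S_\gamma\otimes V$ for a bounded space $V$.

\begin{prop}\label{prop_proj}
For $P\in\Kb(\cP)$ and $X\in\Kb(\cV)$ one has $\Hom_\cT(P,X)=\Hom_{\Kb(\cV)}(P,X)$. The functor $\Kb(\cP)\to\Kb(\cV)/\cN$ is an equivalence.
\end{prop}

\begin{proof}
For the first claim we must show that $\Hom_{\Kb(\cV)}(P,N)=0$ for $P\in\cP$ and $N\in\cN$. The adjunction
\begin{equation}\label{eq_adj}
\Hom(E_\ba XF_\bb,X')\cong\Hom(X,F_\ba X'E_\bb)
\end{equation}
reduces this to $P=S_\gamma\otimes V$. By \eqref{eq_rep}, the Hom complex is then a product of homogeneous components of $\sM(N)$. By Theorem~\ref{thm_basis}, $\sM(N)$ is a finite complex of free modules with exact evaluations. It is exact by Lemma~\ref{lem_split}.

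So the functor is fully faithful. A bounded $S_\gamma$-module has a finite resolution by bounded free modules, since $S_\gamma$ is a polynomial ring. The augmented resolution splits over $\kk$, and so it lies in $\cN$. Hence the essential image contains $(Y,W)$ for all normal $Y$ and all $W$. The complexes $Y_1J_{ij}Y_2W$ and the induction used in Theorem~\ref{thm_basis} give all other pairs.
\end{proof}

Resolving $W$ by free modules, we obtain:

\begin{cor}\label{cor_ext}
Let $Y$ be normal, and let $X=(Y,W)$ and $X'=(Y',W')$ have levels $\gamma,\gamma'$. Then $\Hom_\cT(X,X'[r])$ is the degree zero part of $\mathrm{Ext}^r_{S_\gamma}(W,\cD(Y,Y')_{\gamma-\gamma'}\hot W')$. It equals $\Hom_\cV(X,X')$ for $r=0$, and it vanishes if $r<0$ or $\gamma-\gamma'\notin Q_+$.
\end{cor}

\section{Equivariant sheaves and Cousin complexes}\label{sec_sheaves}

In this section we extend \eqref{eq_H} to a monoidal functor on sheaves. Representations of $\Gm$ are identified with graded spaces, and all bundles are equivariant.

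For $\bc\in\Z^I$, let $\cO(\bc)$ on $\PP^\gamma$ carry the balanced linearization of~\cite{Kh1}: the sections of $\cO(1)$ on $\PP^{n\alpha_i}$ have character $q_i^n+q_i^{n-2}+\dots+q_i^{-n}$. Let $\cO(\bc\infty)$ be the sheaf of functions with a pole of order at most $c_i$ along the hyperplane where the divisor of colour $i$ contains $\infty$. Then
\begin{equation}\label{eq_lin}
\cO(\bc\infty)\cong\cO(\bc)\sh{\textstyle\sum_id_ic_i\gamma^i}.
\end{equation}
A weight $\lambda$ is used as the twist $\bc=(\lambda_i)$.

\vspace{0.07in}

{\bf Cousin complexes.}
For $\delta,\gamma-\delta\in Q_+$, consider the stratum of $\PP^\gamma$ where the divisor of colour $i$ has multiplicity exactly $\delta^i$ at $\infty$. It is the affine space $\mathrm{Spec}\,S_{\gamma-\delta}$, of codimension $|\delta|$. The local cohomology of a vector bundle $\cG$ along it is therefore concentrated in degree $|\delta|$; denote it by $\sC^\delta(\cG)$. These spaces form the global Cousin complex $\sC(\cG)$, see~\cite{Ke}. It is an exact functor of $\cG$ and it computes $\RG(\cG)$. Its differential has components $\partial_i:\sC^\delta\to\sC^{\delta+\alpha_i}$. On $\PP^{\alpha_i}$, the complex $\sC(\cO(c\infty))$ is the natural map $\kk[u]\to V_{i,c}$.

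Let $\bar S_\delta$ be defined like $S_\delta$, but in the variables $u_{i,k}^{-1}$. The addition map $\mathrm{Spec}(S_{\gamma-\delta}\otimes\bar S_\delta)\to\PP^\gamma$ is \'etale along the stratum. Hence $\sC^\delta(\cG)$ is a module over $S_{\gamma-\delta}\otimes\bar S_\delta$.

The preimage of a stratum under $\PP^\gamma\times\PP^{\gamma'}\to\PP^{\gamma+\gamma'}$ is a disjoint union of products of strata. So the K\"unneth formula for local cohomology gives an isomorphism of complexes
\begin{equation}\label{eq_Kunneth}
\sC(\cG)\otimes\sC(\cG')\cong\sC(\cG\star\cG').
\end{equation}
It is associative and graded commutative. The rings $S$ and $\bar S$ act on the left side through $s\mapsto\sum s'\otimes s''$.

Every bundle is a subbundle of a finite sum of shifted line bundles $\cO(\bc\infty)$. In turn, $\cO(\bc\infty)$ is a subbundle of its pushforward from the finite flat cover $(\PP^1)^{|\gamma|}$, which is a convolution of line bundles on the $\PP^{\alpha_i}$. Thus:
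\begin{equation}\label{eq_embed}
\text{$\sC(\cG)$ embeds in a finite sum of shifted tensor products of the complexes $\kk[u]\to V_{i,c}$,}
\end{equation}
and the embedding is induced by a map of bundles. In particular, $\sC^\delta(\cG)$ is bounded.

For $m\ne0$, let $\pi_{i,m}$ act on $\sC^\delta$ as the power sum $\sum_ku_{i,k}^m$, taken in $S_{\gamma-\delta}$ if $m>0$ and in $\bar S_\delta$ if $m<0$. Put
\[
\partial_{i,0}=\partial_i,\qquad\partial_{i,m}=\mathrm{sgn}(m)\,(\partial_i\pi_{i,m}-\pi_{i,m}\partial_i).
\]
These operators are natural in $\cG$. They are odd derivations for \eqref{eq_Kunneth}, since power sums are additive in the set of variables. On the complex $\kk[u]\to V_{i,c}$ we have $\partial_{i,m}(p)=u^mp$.

\begin{lem}\label{lem_line}
One has $\sC^\delta(\cO(\bc\infty))=S_{\gamma-\delta}\otimes\bigotimes_i\bigwedge^{\delta^i}V_{i,c_i}$. If $\delta^i<\gamma^i$, then $\partial_{i,m}(1\otimes\omega)=1\otimes(u^m\wedge\omega)$, with $u^m\in V_{i,c_i}$.
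\end{lem}

\begin{proof}
By \eqref{eq_Kunneth} we may take $\gamma=n\alpha_i$ and $\delta=j\alpha_i$. Write $V=V_{i,c_i}$. The complex $\sC(\cO(\bc\infty))$ embeds in the invariants of the symmetric group in $(\kk[u]\to V)^{\otimes n}$. An invariant of cohomological degree $j$ is determined by its component in $V^{\otimes j}\otimes\kk[u]^{\otimes(n-j)}$. On this component, the embedding is the tensor product of two maps: the inclusion of $S_{\gamma-\delta}$, and the map on top local cohomology at the origin induced by $\bar S_\delta\subset\kk[u_1^{-1},\dots,u_j^{-1}]$ and twisted by $(u_1\cdots u_j)^{c_i}$.

The trace of this extension of rings has a torsion cokernel, so it is onto on top local cohomology. The trace followed by the inclusion is the sum over all permutations, and these act on $V^{\otimes j}$ with signs. So the image of the second map is the image of the antisymmetrizer, which is $\bigwedge^jV$ in any characteristic. Thus $1\otimes\omega$ is the shuffle product of the antisymmetrization of $\omega$ with $1^{\otimes(n-j)}$. Applying the derivation $\partial_{i,m}$ gives the formula.
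\end{proof}

{\bf The functor $\Phi$.}
For a bundle $\cG$ on $\PP^\gamma$, view $\sC^\delta(\cG)$ as an object of $\cV$ of level $\gamma-\delta$. Define
\[
\Phi(\cG)=\Bigl(\ \bigoplus_\delta\sC^\delta(\cG)[-|\delta|],\quad\sum_{i,m}b_{i,-m-1}\otimes\partial_{i,m}\Bigr).
\]
On $\PP^{\alpha_i}$ we have $\Phi(\cO(c\infty))=H_i(c)$.

\begin{prop}\label{prop_Phi}
This defines an exact monoidal functor $\Phi:D^b\Coh^{\Gm}(\PP)\to\cT$. For $\cG$ on $\PP^\gamma$,
\[
\Phi(\cG)_\lambda\simeq\RG(\cG(\lambda))\sh{-(\gamma,\lambda)}\otimes1_\lambda .
\]
\end{prop}

\begin{proof}
Because the $\partial_{i,m}$ are derivations, \eqref{eq_Kunneth} identifies $\Phi(\cG\star\cG')$ with $\Phi(\cG)\Phi(\cG')$. So for a convolution of line bundles on the $\PP^{\alpha_i}$ we get a product of the complexes $H_i(c)$. By \eqref{eq_embed}, it follows for every $\cG$ that the differential is a morphism in $\cV$ and has square zero.

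The differential of $\Phi(\cG)_\lambda$ is $\sum o_{i,-m-1}\partial_{i,m}$. Multiply $\Pi_\lambda\otimes\sC^\delta(\cG)$ by $\prod O_i(u_{i,k})^{-1}$, the product over the variables of $\bar S_\delta$. This is an isomorphism onto $\Pi_\lambda\otimes\sC^\delta(\cG(\lambda\infty))$, of degree $2(\delta,\lambda)$. It is natural and compatible with \eqref{eq_Kunneth}. It takes our differential to the Cousin differential, since by \eqref{eq_embed} this can be checked on $\PP^1$, where it reads $O_i^{-1}(pO_i)=p$. Therefore
\[
\Phi(\cG)_\lambda\cong\sC(\cG(\lambda\infty))\sh{-2(\gamma,\lambda)}\otimes1_\lambda ,
\]
and \eqref{eq_lin} gives the stated formula. By naturality it also holds for finite complexes of bundles. Hence acyclic complexes go to $\cN$, and $\Phi$ descends to the derived category of bundles, which is $D^b\Coh^{\Gm}(\PP)$.
\end{proof}

For $\nu\in Q_+$, let $\kappa_\nu\in\cV$ be the one-dimensional $S_\nu$-module $\kk$ in degree $0$.

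\begin{prop}\label{prop_ff}
For all $\gamma$ and $\nu$, the functor $\cG\mapsto\Phi(\cG)\kappa_\nu$ from bundles on $\PP^\gamma$ to $\cT$ is fully faithful.
\end{prop}

\begin{proof}
Filtering both complexes by their terms gives a spectral sequence for the Hom spaces in $\cT$, with
\[
E_1^{p,r}=\bigoplus_{|\delta'|=|\delta|+p}\Hom_\cT\bigl(\sC^\delta(\cG)\kappa_\nu,\ \sC^{\delta'}(\cG')\kappa_\nu[r]\bigr).
\]
By Corollary~\ref{cor_ext} it lies in the first quadrant, so the morphisms of cohomological degree zero are exactly the chain maps in $\cV$. These are the collections of graded $S_{\gamma-\delta}$-linear maps $\phi^\delta:\sC^\delta(\cG)\to\sC^\delta(\cG')$ that commute with every $\partial_{i,m}$.

By Lemma~\ref{lem_line}, $\sC(\cG)$ is generated by $\sC^0(\cG)$ under the operators $\partial_{i,m}$ and the rings $S_{\gamma-\delta}$ when $\cG$ is a line bundle. The same holds for any bundle, since it is a quotient of a sum of line bundles. So $\phi^0$ determines $\phi$.

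The map $\phi^0$ is a morphism of bundles over the open stratum. The twisting argument of Proposition~\ref{prop_Phi}, with $u^{-c_i}$ in place of $O_i$, shows that the common kernel of the $\partial_{i,-c_i}$ on $\sC^0(\cG)$ is $H^0(\cG(\bc\infty))$. Hence $\phi^0$ takes $H^0(\cG(\bc\infty))$ into $H^0(\cG'(\bc\infty))$. For large $\bc$ the bundle $\cG(\bc\infty)$ is globally generated, so $\phi^0$ extends uniquely to a morphism $\cG\to\cG'$.
\end{proof}

We record the relations among the $H_i(c)$ that will be needed. The projection $V_{i,c}\to V_{i,c+1}$ and multiplication by $u$ give exact triangles
\begin{equation}\label{eq_points}
H_i(c)\to H_i(c+1)\to\one\sh{2d_i(c+1)},\qquad H_i(-1)\sh{2d_i}\xrightarrow{\ u\ }H_i(0)\to\kappa_{\alpha_i}.
\end{equation}
By the bubble slides, the identity of $S_{\alpha_i}$ and multiplication by $\rho_{ij}^{-1}$ on $V_{i,c}$ give isomorphisms of complexes
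\begin{equation}\label{eq_slide}
H_i(c)E_j\cong E_jH_i(c+a_{ij})\sh{-2(\alpha_i,\alpha_j)},\qquad
F_jH_i(c)\cong H_i(c+a_{ij})F_j\sh{-2(\alpha_i,\alpha_j)} .
\end{equation}

\section{Triangular decomposition and the Grothendieck ring}\label{sec_K0}

\subsection{The category \texorpdfstring{$\cE$}{E}}

From now on, thick subcategories are understood to be closed under grading shifts. Define $\cE\subset\cT$ as the thick subcategory generated by the words. It is monoidal and idempotent complete, and evaluation takes it to $\prod_\lambda\Kb(\dot\fU1_\lambda)$.

By \eqref{eq_comm} and \eqref{eq_points}, $\cE$ contains all $H_i(c)$ and all $\kappa_\nu$. By Khovanov's splitting theorem~\cite[Theorem 4.4]{Kh1}, $\cO_{\PP^{n+m}}$ is an equivariant direct summand of $\cO_{\PP^n}\star\cO_{\PP^m}$. So $\Phi(\cO_{\PP^\gamma})$ is a summand of a product of the $H_i(0)$, and it lies in $\cE$.

Put $\HOM(X,D)=\bigoplus_{m,r}\Hom_\cT(X\sh m,D[r])$, graded by $m$. Call $X$ \emph{small} if $\HOM(X,D)$ is bounded for all $D\in\cT$. It suffices to test this on $D\in\cV$. Small objects form a thick subcategory.

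\begin{lem}\label{lem_small}
The objects $E_\ba\Phi(\cG)F_\bb$ are small. Every object of $\cE$ is small.
\end{lem}

\begin{proof}
Line bundles generate $D^b\Coh^{\Gm}(\PP^\gamma)$. Together with \eqref{eq_adj}, this reduces the first claim to $X=\Phi(\cO(\bc\infty))$. Let $D\in\cV$, and write $\sM(D)=Z\hot\bar A$ by Theorem~\ref{thm_basis}. By Lemma~\ref{lem_line}, $X$ lies in $\Kb(\cP)$. So $\HOM(X,D)$ is the cohomology of the complex of graded maps
\[
\phi:\ \bigotimes_i\textstyle\bigwedge^{\delta^i}V_{i,c_i}\lra\sM(D)_{\gamma-\delta},\qquad
(d\phi)(\omega)=\displaystyle\sum_i\sum_{m>c_i}b_{i,-m-1}\,\phi(u^m\wedge\omega).
\]
This is the level $\gamma$ part of the completed Koszul complex of $Z\hot\bar A$ for the variables $b_{i,n}$ with $n<-c_i-1$. In each degree it is a direct product of finite complexes, indexed by a monomial in the $b_{i,n}$ and a basis vector of $\bar A$. Such a complex is acyclic if the monomial contains one of these variables, and it is one-dimensional otherwise. The remaining variables, those with $n\ge-c_i-1$, span a bounded space, and the levels are at most $\gamma$. Hence the cohomology is bounded.

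For the second claim, we show that every product of letters and complexes $H_i(c)$ is small. Induct on the underlying word, as in Theorem~\ref{thm_basis}. By \eqref{eq_slide}, the factors $H_i(c)$ can be gathered at any one position. If the word is normal, gather them between the $E$'s and the $F$'s and use the first claim. Otherwise gather them at one end and apply \eqref{eq_comm} to a pair $F_iE_j$.
\end{proof}

For $t=(\alpha,\gamma,\beta)\in Q_+^3$ put
\[
P_t=\bigoplus_{\ba,\bb}E_\ba S_\gamma F_\bb,\qquad
\Delta_t=\bigoplus_{\ba,\bb}E_\ba\Phi(\cO_{\PP^\gamma})F_\bb,\qquad
A_t=R_\alpha\otimes S_\gamma\otimes R_\beta^{\rm op},
\]
where $\ba$ and $\bb$ have weights $\alpha$ and $\beta$. Choose a well-ordering $\prec$ of $Q_+^3$ that refines the lexicographic order on the pairs $(|\gamma|,|\alpha|+|\beta|)$. Morphisms do not raise the level, and those that preserve it are described by Proposition~\ref{prop_span}(a). So Proposition~\ref{prop_proj} gives, for any bounded $V$,
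\begin{equation}\label{eq_directed}
\HOM(P_s\otimes V,P_t)=0\quad(s\prec t),\qquad\HOM(P_t,P_t)=A_t ,
\end{equation}
with $A_t$ in cohomological degree zero. The action of $A_t$ is faithful by Theorem~\ref{thm_nondeg}.

Let $\cT_{\preceq t}$ be the thick subcategory generated by all $P_s\otimes V$ with $s\preceq t$. Let $\cE_{\preceq t}\subset\cE$ be the thick subcategory generated by the $\Delta_s$ with $s\preceq t$. Define $\cT_{\prec t}$ and $\cE_{\prec t}$ in the same way. Projection to the degree zero term is a map
\begin{equation}\label{eq_top}
\Delta_t\lra P_t,\qquad\text{with cone in }\cT_{\prec t}.
\end{equation}
By induction on $t$, the category $\cT_{\preceq t}$ is also generated by the $\Delta_s\otimes V$ with $s\preceq t$.

The proof of the next lemma is a standard argument for compact objects; compare~\cite{Ne,BV}.

\begin{lem}\label{lem_factor}
A morphism from a small object $X$ to an object $D\in\cT_{\preceq t}$ factors through an object of $\cE_{\preceq t}$. The same holds with $\prec$ in place of $\preceq$.
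\end{lem}

\begin{proof}
The class of those $D$ for which this holds for all small $X$ is closed under shifts and summands. By Proposition~\ref{prop_proj} and the definition of $\hot$,
\[
\Hom_\cT(X,\Delta_s\otimes V)=\prod_m\Hom_\cT(X,\Delta_s\sh m)\otimes V_m .
\]
For small $X$ this product is finite. So any such morphism factors through $\Delta_s\otimes V'$ with $V'$ finite-dimensional, and the class contains the $\Delta_s\otimes V$ with $s\preceq t$.

It remains to treat a triangle $D'\to D\to D''$ with $D',D''$ in the class. The composite $X\to D''$ factors through some $X''\in\cE_{\preceq t}$. The fibre $X_1$ of $X\to X''$ is small, and $X_1\to D$ lifts to $D'$. The lift factors through some $X'\in\cE_{\preceq t}$. Let $X_2$ be the fibre of $X_1\to X'$. The composite $X_2\to D$ is zero, so $X\to D$ factors through the cone of $X_2\to X$. This cone is an extension of $X''$ by $X'$.
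\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_PBW}]
Hom spaces in $\cE$ are finite-dimensional by Lemma~\ref{lem_small}. Every object of $\cT$ lies in some $\cT_{\preceq t}$. Applying Lemma~\ref{lem_factor} to identity maps, we see that $\cE$ consists exactly of the small objects, that $\cE=\bigcup_t\cE_{\preceq t}$, and that $\cE\cap\cT_{\prec t}=\cE_{\prec t}$. In particular, $\Phi$ takes values in $\cE$.

The same lemma says that every morphism from $\cE_{\preceq t}$ to $\cT_{\prec t}$ factors through $\cE_{\prec t}$. By the usual criterion~\cite[Proposition 10.2.6]{KS}, the functor
\[
\cE_{\preceq t}/\cE_{\prec t}\lra\cT/\cT_{\prec t}
\]
is fully faithful. By \eqref{eq_directed}, $P_t$ generates a thick subcategory of $\cT$ equivalent to $\Kb(A_t\text{-proj})$, and this subcategory is right orthogonal to $\cT_{\prec t}$. So it also embeds fully faithfully in $\cT/\cT_{\prec t}$. Its image is thick, because it is idempotent complete.

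By \eqref{eq_top}, the first image is contained in the second. Conversely, since $\kk$ is algebraically closed and $S_\gamma$ is connected graded, each indecomposable projective $A_t$-module is, up to shift, cut out by a tensor product of primitive idempotents of $R_\alpha$ and $R_\beta^{\rm op}$. These idempotents also act on $\Delta_t$, compatibly with \eqref{eq_top}. Hence the two images agree.
\end{proof}

Put $k_\gamma=\prod_iK_i^{-\gamma^i}\bmat{K_i}{\gamma^i}{\gamma^i}$, and let $U^-_{\cA,\beta}$ be the part of $U_\cA^-$ of weight $-\beta$.

\begin{cor}\label{cor_K0E}
Evaluation $K_0(\cE)\to\prod_\lambda\dot U1_\lambda$ is injective. Its image is the subalgebra
\[
U^{\rm pol}_\cA=\bigoplus_{\gamma,\beta\in Q_+}U^+_\cA\;k_\gamma\;K_{-\beta}\,U^-_{\cA,\beta}\ \subset\ U_\cA .
\]
\end{cor}

\begin{proof}
The sequence of groups $K_0$ attached to a Verdier quotient is right exact. So by Theorem~\ref{thm_PBW} and induction on $t$, the $\cA$-module $K_0(\cE)$ is spanned by the classes of the objects $X^+\Phi(\cO_{\PP^\gamma})X^-$. Here $X^+$ and $X^-$ run over the indecomposable summands of the words $E_\ba$ and $F_\bb$, up to isomorphism and shift.

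The equivariant Euler characteristic of $\cO(c)$ on $\PP^{n\alpha_i}$ is the balanced $q_i$-binomial coefficient with entries $n+c$ and $n$, for all $c\in\Z$; see~\cite[Section 4]{Kh1}. By Proposition~\ref{prop_Phi}, the class of $\Phi(\cO(c))$ therefore evaluates to
\begin{equation}\label{eq_class}
K_i^{-n}\bmat{K_i}{n+c}{n}.
\end{equation}
So our spanning set evaluates to the elements $v^+k_\gamma K_{-\beta}v^-$, where $v^+$ and $v^-$ run over $\cA$-bases of $U^+_\cA$ and $U^-_{\cA,\beta}$. The $k_\gamma$ are linearly independent, since the $i$-th factor of $k_\gamma$ is a polynomial of degree $\gamma^i$ in $K_i^{-2}$. By the triangular decomposition of $U$, all these elements are linearly independent.
\end{proof}

\subsection{Adjoining the objects \texorpdfstring{$\sK_\mu$}{K}}

Multiplication by $\kappa_\nu$ raises the level of a pair $(Y,W)$ by $\nu$. It changes neither the underlying space of $W$ nor the matrices of morphisms. The identity maps of underlying spaces give natural identifications
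\begin{equation}\label{eq_kappa}
\kappa_\nu\kappa_{\nu'}=\kappa_{\nu+\nu'},\qquad\kappa_\nu X=X\kappa_\nu\sh{-2(\nu,\wt X)}
\end{equation}
in $\cV$. All diagrams built from these identifications commute, and they descend to $\cE$. Also $(\kappa_\nu)_\lambda=1_\lambda\sh{-2(\nu,\lambda)}$, so that $[\kappa_\nu]=K_{-2\nu}$.

For each $\mu\in\Xi$ take a copy of $\cE$, and write its objects as $X\sK_\mu$. Connect these copies by the exact functors
\[
X\sK_\mu\longmapsto(X\kappa_\nu)\sK_{\mu+2\nu},\qquad\nu\in Q_+ .
\]
Over each coset of $2Q$ in $\Xi$ this is a directed system. Define $\cU$ to be the direct sum, over the cosets, of the colimits of these systems. Any finite diagram in a colimit is defined at some stage. Hence $\cU$ is triangulated and idempotent complete, and $K_0$ commutes with the colimits. For $X'$ homogeneous in weight, set
\[
(X\sK_\mu)(X'\sK_{\mu'})=\bigl(XX'\sh{(\mu,\wt X')}\bigr)\sK_{\mu+\mu'},\qquad(X\sK_\mu)_\lambda=X_\lambda\sh{(\mu,\lambda)} .
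\]
By \eqref{eq_kappa}, both formulas are compatible with the transition functors. They make $\cU$ monoidal and extend evaluation to it. Put
\[
\sE_i=E_i,\qquad\sF_i=\sK_{\alpha_i}F_i\sh{d_i},\qquad\Psi(\cG)=\Phi(\cG)\sK_\gamma\quad\text{for $\cG$ on $\PP^\gamma$}.
\]

\begin{proof}[Proof of Theorem~\ref{thm_main}]
By Corollary~\ref{cor_K0E}, evaluation identifies the Grothendieck group of the summand for a coset $C$ with the increasing union $\bigcup_{\mu\in C}U^{\rm pol}_\cA K_\mu$. This union lies in the span of the subspaces $U^+K_{\mu-\beta}U^-_\beta$, over $\mu\in C$ and $\beta\in Q_+$. These spans form a direct sum as $C$ varies. So $K_0(\cU)$ is identified with a subalgebra of $U_\cA$. It contains $K_\mu$, $e_i^{(n)}$ and $K_i^{-n}f_i^{(n)}$, and hence it is all of $U_\cA$.

Part (d) follows from the definitions, Proposition~\ref{prop_Phi}, and the conservativity of evaluation on $\cT$. Part (b) follows from Propositions~\ref{prop_Phi} and~\ref{prop_ff} and from \eqref{eq_class}. For (c), multiply \eqref{eq_comm} on the left by $\sK_{\alpha_i}\sh{d_i}$ and use \eqref{eq_lin}.

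The generation statement in (a) holds by the definition of $\cE$. By Corollary~\ref{cor_ext} and \eqref{eq_directed}, the graded space of morphisms $E_\ba\kappa_\nu\to E_\bb\kappa_\nu$ in $\cT$ is $R(\ba,\bb)$ for every $\nu$, so it is unchanged in the colimit. The same argument applies to the $F_\bb$. Finally, a product of the $\sF_i$ of weight $-\beta$ is $\sK_\beta F_\bb\sh{(\beta,\beta)/2}$ for the corresponding sequence $\bb$.
\end{proof}

\begin{example}
In weight $\lambda$, the first term of \eqref{eq_triangle} becomes $\RG(\PP^1,\cO(\lambda_i-1))\otimes1_\lambda$. For $\lambda_i\ge0$ only $H^0$ is present, and the triangle becomes the decomposition of $E_iF_i1_\lambda$ into $F_iE_i1_\lambda$ and $\lambda_i$ copies of $1_\lambda$. For $\lambda_i\le0$ only $H^1$ is present, and it becomes the decomposition of $F_iE_i1_\lambda$. The two cases of (U1) thus come from a single triangle.
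\end{example}

\begin{remark}
By \eqref{eq_points}, $\Psi$ takes the skyscraper sheaves at $\infty$ and $0$ in $\PP^{\alpha_i}$ to $\sK_{\alpha_i}$ and $\sK_{-\alpha_i}$. The skyscraper at the divisor $0+\infty$ therefore goes to the unit object, as it does in the colimit of~\cite{Kh2}. Our labelling of line bundles differs from that of~\cite{Kh1,Kh2}. There, $\cO(-c)$ on $\PP^n$ corresponds to $\bmat Kcn$, while here it corresponds to $\bmat K{n-c}n$, in accordance with part (d) of Theorem~\ref{thm_main}.
\end{remark}

\section{Proof of Proposition~\ref{prop_span}}\label{sec_span}

Call a morphism of $\cD$ \emph{plain} if it is a finite linear combination of composites of the layers $x,\tau,\eta,\varepsilon$. The level zero part of $\cD$ is the closure of the plain morphisms. We use the relations \eqref{eq_transfer} throughout.

\vspace{0.07in}

{\bf Plain morphisms.}
Consider contravariant graded modules $N$ over the KLR category. Let $\Res_iN=N(E_i\otimes-)$, and let $\Ind_i$ be its left adjoint, which takes $R(-,\ba)$ to $R(-,i\ba)$. Both functors preserve direct sums and surjections. The morphisms $x,\tau$ act on products of the $\Ind_i$, and we let $\eta,\varepsilon$ act as the unit and the counit. Statement (M) says that
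\begin{equation}\label{eq_Mackey}
\bigl(\sigma,(x^n\eta)_{n\ge0}\bigr):\ \Ind_j\Res_iN\ \oplus\ \delta_{ij}\bigoplus_{n\ge0}N\lra\Res_i\Ind_jN
\end{equation}
is onto for representable $N$. Hence it is onto for all $N$.

For a word $Y$, replace each $E_i$ by $\Ind_i$ and each $F_i$ by $\Res_i$, and apply the resulting functor to $R(-,\emptyset)$. Call the result $N_Y$. Let $N'_Y$ be the module whose value on $E_\ba$ is the space of plain morphisms $E_\ba\to Y$. Adjunction gives $\Res_iN'_Y\cong N'_{F_iY}$, and $\psi\otimes r\mapsto(E_i\otimes\psi)r$ gives a map $\Ind_iN'_Y\to N'_{E_iY}$. Together they define maps $N_Y\to N'_Y$. These commute with every plain layer, by the interchange law and the adjunction identities. The identity of $E_\ba$ is in the image of $N_{E_\ba}$. Therefore $N_Y\to N'_Y$ is onto for every $Y$.

Plain morphisms $E_{\ba'}F_{\bb'}\to Y$ are the mates of plain morphisms $E_{\ba'}\to YE_{\bb'}$. This has two consequences.

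First, take $Y=E_\ba F_\bb$. The value of $N_{YE_{\bb'}}$ on $E_{\ba'}$ is spanned by tensors $s\otimes r$, with $s\in R(\bb\be,\bb')$ and $r\in R(\ba',\ba\be)$. The mate of the image of $s\otimes r$ is the element displayed in (a). These elements span a finite-dimensional, hence closed, subspace in each degree. This proves (a).

Second, take $Y=Y_1F_iE_jY_2$. By \eqref{eq_Mackey}:
\begin{enumerate}
\item[($*$)] A plain morphism from a normal word to $Y_1F_iE_jY_2$ is a sum of plain morphisms that end in $Y_1\otimes\sigma\otimes Y_2$ or, if $i=j$, in some $Y_1\otimes x^n\eta\otimes Y_2$.
\end{enumerate}

{\bf Moving the cups to the bottom.}
Let $\sM'(Y)\subset\sM(Y)$ be the closed span of the elements $\psi\zeta_\bb z$, with $z\in Z$ and $\psi:E_\bb F_\bb\to Y$ plain. We claim that $\sM'=\sM$. Since $1\in\sM'(\one)$, it is enough to show that composition with any layer preserves $\sM'$. This is clear for plain layers. A layer $b_{i,n}$ slides to the outer region by (U4), at the cost of a convergent sum of terms with extra dots. So it preserves $\sM'$ too.

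It remains to treat the layers $\zeta_i$. A \emph{gap} of $Y$ is a position between two adjacent letters or at one end. Call a gap \emph{good} for $\xi\in\sM'(Y)$ if inserting any $\zeta_i$ there, on top of $\xi$, gives an element of $\sM'$. We use three rules.
\begin{enumerate}
\item[(i)] A gap that is good for $\xi$ remains good after a plain layer is applied entirely on one side of it. This is the interchange law.
\item[(ii)] If the gap just to the right of a letter $E_j$ is good, so is the gap just to its left. This follows from \eqref{eq_move} with $p=1$, whose other layers are plain layers and bubbles.
\item[(iii)] If the gap just to the left of a letter $F_j$ is good, so is the gap just to its right.
\end{enumerate}
To prove (iii), insert $\eta$ to the left of the good gap, turning $F_j$ into $F_jE_jF_j$. The gap to the right of $E_j$ is good by (i). The gap to its left is then good by (ii). Now apply $\varepsilon$ to $E_jF_j$. This recovers $\xi$, and (i) gives the claim.

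We show that all gaps are good for $\xi=\psi\zeta_\bb z$, by induction on the number of layers of $\psi$. If there are none, the middle gap of $E_\bb F_\bb$ is good, because inserting a cup there gives $\zeta_{\bb i}z$. Rules (ii) and (iii) give the other gaps. Suppose that all gaps are good for $\xi$, and apply one more plain layer. By (i), all gaps are still good, except possibly the one between the two outputs of a layer $\tau$ or $\eta$. In both cases the right output is a letter $E_j$, and the gap to its right is good. So (ii) applies. By continuity, $\sM'=\sM$.

Part (c) follows. The image of the last differential is a closed $Z$-submodule of $\sM(Y_1F_iE_jY_2)$, and by ($*$) it contains every $\psi\zeta_\bb$.

\vspace{0.07in}

{\bf Normal words.}
Let $\sM''(E_\ba F_\bb)$ be the image of the map in (b). It is a closed $Z$-submodule, and it contains $\zeta_\bb$ when $\ba=\bb$. By (a) and the equality $\sM'=\sM$, it suffices to show that the spaces $\sM''$ are preserved by the morphisms $r\otimes s^\vee$ and by a cap $\varepsilon$ in the middle.

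For $r\otimes1$ this is clear, and for $1\otimes s^\vee$ it is (U2). For the cap, let $r\in R(\bb j,\ba j)$. Then
\[
(E_\ba\otimes\varepsilon\otimes F_\bb)(r\otimes F_{\bb j})\zeta_{\bb j}=(\mathrm{tr}(r)\otimes F_\bb)\zeta_\bb,\qquad
\mathrm{tr}(r)=(E_\ba\otimes\varepsilon)(r\otimes F_j)(E_\bb\otimes\zeta_j).
\]
By the mirror form of (M) there are two cases. If $r=r'\otimes x^n$, then $\mathrm{tr}(r)=r'\otimes b_{j,n}$. If $r=(r'\otimes E_j)(1\otimes\tau)(r''\otimes E_j)$, then both strands of $\tau$ have colour $j$, and the mate of the curl relation gives
\[
\mathrm{tr}(r)=-\sum_{n\ge0}r'(1\otimes x^n)r''\otimes b_{j,-n-1}.
\]
In both cases, slide the bubble to the left across $E_\ba$ by (U4). The result is a convergent sum of elements $(\tilde r\otimes F_\bb)\zeta_\bb\,b_{j,m}$ with $\tilde r\in R(\bb,\ba)$, and so it lies in $\sM''$. This proves (b). \hfill$\square$

\end{document}
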